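# A strict inequality between the tensorial and vectorial exponents of the $d=3$ O(2) model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the rank-two tensorial correlations of the three-dimensional O(2) model by rigorous methods. We prove that the tensorial susceptibility is at most $CB^{1-\kappa}$, where $B$ is the bubble diagram and $\kappa>0$ is an absolute constant, and that $B$ diverges at the critical point. If the exponents exist, it follows that $\eta_T\ge 1+2\eta+\kappa(1-2\eta)$. For a power-law two-point function we show that $\eta<1/2$, so that $\beta_T>2\beta$. The same estimate improves the mean-field bound on the susceptibility by a power of $B$.

## 1 Introduction

The symmetric traceless part of $\mathbf v_x\otimes\mathbf v_x$ is the nematic order parameter of an O($N$) spin model. In a Gaussian theory its exponent $\beta_T$ equals $2\beta$, which in three dimensions means $\eta_T=1+2\eta$.

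Ballesteros, Fernández, Martín-Mayor and Muñoz Sudupe [1] found by simulation that this relation fails for $N=2,3,4$. For $N=2$ they obtained $\eta=0.0424(23)$ and $\eta_T=1.489(4)$. Later Monte Carlo and bootstrap work is much more precise [2,3]. For instance, [3] gives $\eta=0.038176(44)$ and $\eta_T=1.47258(22)$. The weak inequality $\eta_T\ge1+2\eta$ is the first case of the charge convexity conjecture [4].

Much less has been proved. For $N=2$ the weak inequality follows from classical correlation inequalities [5], and $0\le\eta\le1$ follows from [6,7]. These inequalities also hold for a Gaussian field, so they cannot separate $\beta_T$ from $2\beta$. We know of no proof of the strict inequality for any $N\ge 2$.

The closest results concern the Ising model, which has no tensorial channel. Duminil-Copin and Panis [8] proved that its bubble diagram diverges and that $\eta\le1/2$. Recent work of Huang, and of Chang, Liu, Ma and Xu, gives the stronger bound $B(L)\le CL^3G(Le_1)^2$. We know that work only through the account in [9], which also mentions a finite-graph "one-bubble" inequality of Huang. In four dimensions, Aizenman and Duminil-Copin [10] improved the tree diagram bound by a small power of the bubble.

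In this paper we treat $N=2$. Our main result, Theorem 1, shows that tensorial correlations fall below their Gaussian size by a power of the bubble diagram. It assumes neither scaling nor the existence of exponents. Theorem 2 shows that this gain is unbounded at the critical point, and the Corollary turns the two theorems into $\beta_T>2\beta$.

The new ingredients are a finite-graph inequality (Proposition 3) and its iteration over scales. The representation behind them combines Ginibre's duplicated system [11], the path switching of van Engelenburg and Lis [12] and the local times of Brydges, Fröhlich and Spencer [13]. The use of second moments for path intersections goes back to [14]. Theorem 2 follows the reflection strategy of [8], with the folded currents of [15].

## 2 The model

The spins are $\mathbf v_x=(\cos\theta_x,\sin\theta_x)$, $x\in\mathbb Z^3$, with weight $\exp[K\sum_{\langle x,y\rangle}\cos(\theta_x-\theta_y)]$. We take the infinite volume limit with free boundary conditions.

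For an integer charge distribution $A$, let $\langle A\rangle=\langle e^{i\sum_xA_x\theta_x}\rangle$. In such expressions a site stands for a unit charge at that site. Define
$$
G(x,y)=\langle x-y\rangle,\qquad Q(w;a,b)=\langle a+b-2w\rangle,\qquad T(x)=Q(0;x,x).
$$
Thus $T(x)=\langle\cos2(\theta_x-\theta_0)\rangle$ is twice the correlation of the traceless tensor of [1].

Write $G(x)=G(0,x)$ and $G_m=G(me_1)$. Let $|x|$ be the maximum norm and $\|x\|=|x|+1$. For integers $L\ge1$ put
$$
\chi(L)=\sum_{|x|<L}G(x),\qquad \chi_T(L)=\sum_{|x|<L}T(x),\qquad B(L)=\sum_{|x|<L}G(x)^2 .
$$
Without an argument, these symbols denote the full sums. The critical coupling is $K_c=\sup\{K:\chi<\infty\}$, and throughout $0<K\le K_c$. The signs $\lesssim$ and $\asymp$ hide absolute constants.

We use reflection positivity and the following known facts.

* **Ginibre [11].** $\langle A\rangle$ is nonnegative and increasing in the couplings, and $2\langle A\rangle\langle A'\rangle\le\langle A+A'\rangle+\langle A-A'\rangle$. In particular, correlations are left-continuous in $K$.
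* **Messager–Miracle-Solé [16].** $G_m$ is nonincreasing, and $G_{3|x|}\le G(x)\le G_{|x|}$.
* **Criticality [6,7].** $0<K_c<\infty$, and $\chi\to\infty$ as $K\uparrow K_c$.

The next lemma is the sliding-scale infrared bound of [10]. It is stated there for one-component models, so we repeat the proof.

**Lemma 1.** *If $\ell\le L$, then $\chi(L)/L^2\lesssim\chi(\ell)/\ell^2$.*

*Proof.* We may assume $K<K_c$. By reflection positivity through site and bond planes, $\hat G(k)$ is, as a function of one coordinate $s=k_i$, a positive mixture of the kernels $(1-\tau^2)/(1-2\tau\cos s+\tau^2)$ with $0\le\tau<1$. Hence $\hat G$ decreases and $(1-\cos s)\hat G$ increases for $s\in[0,\pi]$. Therefore
$$
\hat G(k)\le\hat G(|k|,0,0)\lesssim\big(1+(\ell|k|)^{-2}\big)\,\hat G(1/\ell,0,0).
$$
Diagonal reflections give the same representation for $\hat G(k)+\hat G(k+(\pi,\pi,0))$ as a function of $k_1-k_2$, with $k_1+k_2$ and $k_3$ fixed. So for $0<s\le1$,
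$$
\hat G(s,0,0)\le2\hat G(s/2,s/2,0)\le4\hat G(s/2,s/4,s/4)\le4\hat G(k)\qquad\text{if }|k|\le s/4 .
$$
The Fourier transform of $\prod_i(1-|x_i|/\ell)_+$ lies in $[0,\ell^3]$, has mean one, and is $\gtrsim\ell^3$ for $|k|\le1/(4\ell)$. Integrating the second display against it, with $s=1/\ell$, gives $\hat G(1/\ell,0,0)\lesssim\chi(\ell)$. Integrating the first display against the same kernel at scale $2L$ gives $\chi(L)\lesssim(L/\ell)^2\hat G(1/\ell,0,0)$. ∎

We need two smoothed versions of $G$:
$$
g(n)=n^{-3}\chi(n),\qquad h(n)=n^{-4}\sum_{|x|<n}\|x\|\,G(x).
$$
They satisfy
$$
G(x)\lesssim h(\|x\|)\le g(\|x\|),\qquad h(n)\asymp h(n')\ \ (n\le n'\le2n),\qquad \sum_xh(\|x\|)\lesssim\chi. \tag{1}
$$
The first bound holds because $G(y)\ge G(x)$ for $|y|\le|x|/3$. The second follows from the first and the monotonicity of $G_m$. The third follows by exchanging sums.

On dyadic scales put $\chi_j=\chi(2^j)$, $g_j=g(2^j)$, $u_j=8^jg_j^2$ and $U_j=\sum_{i\le j}u_i$. Then $u_0=1$ and
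$$
g_j\lesssim2^{i-j}g_i\ \ (i\le j),\qquad u_{j+1}\asymp u_j,\qquad U_j\asymp B(2^j). \tag{2}
$$
The first two relations follow from Lemma 1. The bound $B(2^j)\lesssim U_j$ follows from (1). For the converse, Cauchy–Schwarz gives $u_i\lesssim2^{-i}\sum_{|x|<2^i}\|x\|G(x)^2$, and we sum over $i\le j$.

## 3 The method

In this section the graph is finite, with couplings $J_e\ge0$. We write $Z(A)$ for the unnormalized correlation and $Z=Z(0)$. The lemmas and the proposition pass to $\mathbb Z^3$ by taking limits.

### 3.1 Pairings

Let $M$ be a multigraph with $M_e$ labelled copies of each edge $e$, and let $W(M)=\prod_e(J_e/2)^{M_e}/M_e!$. Let $O_M(A)$ be the number of orientations of $M$ whose divergence (out-degree minus in-degree) is $A$. Expanding the exponential gives $Z(A)=\sum_MW(M)O_M(A)$, and
$$
Z(A)Z(A')=\sum_MW(M)\,O_M(A+A')\,O_M(A-A'). \tag{3}
$$
To see (3), colour the edges of the two factors red and blue. An oriented, coloured multigraph is the same as a pair of orientations: the given one, and the one with the blue edges reversed.

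Attach labelled *legs* to some sites. A *pairing* matches, at each site $x$, the $2k_x$ half-edges and legs present there. It decomposes $M$ into closed loops and into *strands* joining legs. Give it the weight $2^{\#\text{loops}}/\prod_xk_x!$. For a matching $P$ of the legs, let $Y_M(P)$ be the total weight of the pairings that induce $P$.

If the legs are given signs, with total charge $A$, then
$$
O_M(A)=\sum_{P\text{ joining }+\text{ to }-}Y_M(P). \tag{4}
$$
Indeed, each orientation is compatible with $\prod_xk_x!$ pairings, and each such pairing with $2^{\#\text{loops}}$ orientations. Permuting legs attached to the same site does not change $Y_M$. We abbreviate
$$
[P]_F=Z^{-2}\sum_MW(M)\,O_M(F)\,Y_M(P)\ \ge0 .
$$

**Lemma 2.** *For any sites,*
$$
2[ab|cd]_{a+b-c-d}=G(a,c)G(b,d)+G(a,d)G(b,c)-\langle a+b-c-d\rangle, \tag{5}
$$
$$
Q(w;a,b)\,G(w,c)\le Q(w;a,c)\,G(w,b)+Q(w;c,b)\,G(w,a), \tag{6}
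$$
$$
\operatorname{Cov}\big(\cos(\theta_a-\theta_b),\cos(\theta_c-\theta_d)\big)\le\tfrac12\langle a+b-c-d\rangle. \tag{7}
$$
*In particular, $Q(w;a,b)\le2G(w,a)G(w,b)$.*

*Proof.* By (3) and (4), the three terms on the right of (5) are $[ab|cd]+[ac|bd]$, $[ab|cd]+[ad|bc]$ and $[ac|bd]+[ad|bc]$.

With $F=a+b+c-3w$, the left side of (6) is $[ac|bw]+[aw|bc]$. The right side is the same sum plus $2[ab|cw]$.

By (3), the covariance in (7) equals $\frac12Z^{-2}\sum_MW(M)\big(Y_M(ad|bc)-Y_M(ac|bd)\big)^2$. Replacing the difference by the sum gives the right side. ∎

### 3.2 A quadratic inequality

We first describe how to remove some strands from a pairing. Let $M_1$ be their edges and $n_x$ the number of pairs they use at $x$. Let $M'$ and $k'_x$ be the same data for the rest, so that $k_x=n_x+k'_x$.

Summing over $M$ and the subset $M_1$ amounts to summing over $M_1$ and $M'$ with weight $W(M_1)W(M')$. The orientation counted by $O_M(F)$ splits into an orientation $o_1$ of $M_1$ and one of $M'$. If the rest has two legs $c,d$, the sum over its pairings is $O_{M'}(c-d)\prod_xk'_x!$. The remaining factors are
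$$
\frac{k'_x!}{(k'_x+n_x)!}=\int_0^1(1-t_x)^{k'_x}\lambda_{n_x}(dt_x),\qquad \lambda_0=\delta_0,\quad\lambda_n(dt)=\frac{t^{n-1}dt}{(n-1)!}. \tag{8}
$$
The product $\prod_x(1-t_x)^{k_x'}$ changes the couplings in $W(M')$ to $J_{xy}\sqrt{(1-t_x)(1-t_y)}$, and leaves over a factor $\sqrt{(1-t_c)(1-t_d)}$. We write $Z_t$ for correlations with these couplings. The sum over $M'$ can now be done with (3).

**Proposition 3.** *For any sites $a,b,c$ and any function $f\ge0$,*
$$
\Big(\sum_wf(w)\,Q(w;a,b)\,G(w,c)\Big)^2\le4\,G(a,c)G(b,c)\sum_{w,w'}f(w)f(w')\,Q(w;a,w')\,Q(w';b,w). \tag{9}
$$

*Proof.* Take $F=a+b-c-d$ and remove the strand joining $a$ to $b$. The charge $q=\frac12(a+b-\operatorname{div}o_1)$ is an integer, because $M_1$ is a path from $a$ to $b$. The sum over $M'$ contains $O_{M'}(2q-c-d)\,O_{M'}(c-d)$, so it gives $Z_t(q-c)Z_t(q-d)$. Hence
$$
[ab|cd]_F=\int\psi(c)\psi(d)\,d\mu,\qquad\psi(c)=\sqrt{1-t_c}\;Z_t(q-c). \tag{10}
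$$
Here $\mu$ is a positive measure on the strand, $o_1$ and $t$. It depends on $a,b$ but not on $c,d$.

Since $t\lambda_n=n\lambda_{n+1}$, inserting $t_w$ in (10) multiplies each term by $n_w/(k_w+1)$. This is exactly the effect of choosing one of the $n_w$ visits of the strand to $w$ and cutting it there with two new legs, which raises $k_w$ by one. A second insertion cuts either of the two resulting strands. Therefore, also when $w=w'$,
$$
\int t_w\,\psi(c)\psi(d)\,d\mu=[aw|wb|cd]_F,
$$
$$
\int t_wt_{w'}\,\psi(c)\psi(d)\,d\mu=[aw|ww'|w'b|cd]_F+[aw'|w'w|wb|cd]_F .
$$

Put $X(w)=t_w\psi(w)$, and take $d=w$ in the first formula. There are six matchings of $a,b,c$ with three legs at $w$. They have equal weights, which sum to $O_M(a+b+c-3w)$. By (3),
$$
\int X(w)\,\psi(c)\,d\mu=\tfrac16\,Q(w;a,b)\,G(w,c).
$$

In the second formula take $(c,d)=(w,w')$, so that $F=a+b-w-w'$. Give the sign $+$ to $a$ and to the three legs at $w'$, and the sign $-$ to the other four legs. Of the 24 matchings in (4), 18 do not join $a$ to $b$. Each of these has the weight of $(aw|ww'|w'b|ww')$, so this weight is at most $\frac1{18}O_M(a-b+3w'-3w)$. By (3), and by the same argument with $w$ and $w'$ exchanged,
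$$
\int X(w)X(w')\,d\mu\le\tfrac1{18}\big[Q(w;a,w')\,Q(w';b,w)+Q(w';a,w)\,Q(w;b,w')\big].
$$

Finally, $\int\psi(c)^2d\mu\le G(a,c)G(b,c)$ by (5). The Cauchy–Schwarz inequality for $\psi(c)$ and $\sum_wf(w)X(w)$ gives (9). ∎

The useful feature of (9) is that the same function $Q$ appears on both sides. On the right it is evaluated at the shorter distance $|w-w'|$.

### 3.3 Reflections

Let $\Pi$ be a plane $x_i=s$ or $x_i+x_j=s$ with $s\in\mathbb Z$. Let $\rho$ be the reflection in $\Pi$, and $H$ one of the two open half-spaces. Work in a finite $\rho$-symmetric volume.

Colour red the edges meeting $H$. Reflect the edges meeting $\rho H$ and colour them blue. For $A,A'$ supported in $H\cup\Pi$, the proof of (3) gives
$$
Z(A+\rho A')=\sum_{M,M_0}W(M)W(M_0)\,O_{M+M_0}(A+A')\,O^\Pi_M(A-A'). \tag{11}
$$
Here $M$ consists of edges meeting $H$, and $M_0$ of edges inside $\Pi$. In $O^\Pi_M$ the divergence is prescribed only on $H$.

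We now pair only at sites of $H$, so that a strand may end on $\Pi$. A strand with both ends on $\Pi$ is called an *arch* and has weight 2, like a loop. A leg of either sign may be joined to $\Pi$, and a leg lying on $\Pi$ counts as joined to it. With these conventions (4) holds for $O^\Pi_M$.

Let $\{P\}_F$ be the sum (11), divided by $Z$, with $A+A'=F$ and with $Y_M(P)$ in place of $O^\Pi_M$. The legs are the charges displayed in $F$. The symbol $P$ lists the strands between legs, and all other legs are joined to $\Pi$. For example,
$$
G(a,c)-G(a,\rho c)=\{ac\}_{a-c}. \tag{12}
$$
Put $\Delta_a(A)=\langle a+A\rangle-\langle\rho a+A\rangle$.

**Lemma 4.** *Let $a\in H$.*

1. *If $b,w\in H$, then $Q(w;a,b)\ge Q(\rho w;a,b)$.*
2. *If $v,x,z\in H\cup\Pi$, then $\Delta_a(\rho v-x-z)\ge\{ax\}_{a+v-x-z}$.*
3. *If $x,z\in H$ and $b$ is any site, then $\Delta_a(b-x-z)\ge\Delta_a(b-\rho x-\rho z)$.*

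*Proof.* The two sides of (i) have the same $F$ in (11). Their last factors are $O^\Pi_M(a+b-2w)$ and $O^\Pi_M(a+b+2w)$. The latter counts only pairings in which every leg is joined to $\Pi$, and these are also counted by the former.

With $F=a+v-x-z$, formula (4) gives
$$
\Delta_a(\rho v-x-z)=\{ax\}+\{az\}+\{av\},
$$
$$
\Delta_a(v-x-z)=\{ax\}+\{az\}+\{ax|vz\}+\{az|vx\}-\{av\}.
$$
The first line proves (ii). The sum of the two lines is nonnegative. This proves (iii), because $\Delta_a(b-\rho x-\rho z)=-\Delta_a(\rho b-x-z)$ and one of $b,\rho b$ lies in $H\cup\Pi$. ∎

## 4 Critical exponents

We now return to $\mathbb Z^3$ and prove the main estimate.

**Theorem 1.** *There is an absolute constant $\kappa\in(0,1)$ such that, for all $0<K\le K_c$ and all sites $a,b$,*
$$
Q(0;a,b)\lesssim B\big(\min(\|a\|,\|b\|)\big)^{-\kappa}\,h(\|a\|)\,h(\|b\|). \tag{13}
$$
*Consequently, for all $x$ and $L$,*
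$$
T(x)\lesssim B(\|x\|)^{-\kappa}g(\|x\|)^2,\qquad\chi_T(L)\lesssim B(L)^{1-\kappa}. \tag{14}
$$

*Proof.* Define
$$
p_j=\sup_{\|a\|,\|b\|\ge2^j}\frac{Q(0;a,b)}{h(\|a\|)h(\|b\|)},\qquad D_j=\sum_{i\le j}p_i^2u_i,\qquad S_n=\sum_{j\le n}\frac{u_j}{D_j}.
$$
The $p_j$ are positive and nonincreasing, and $p_0\lesssim1$ by Lemma 2 and (1). We prove that $p_n^2S_n\lesssim1$ and then solve this recursion.

*Step 1: pairs in one chamber.* A chamber is an image of $\{x_1\ge x_2\ge x_3\ge0\}$ under a symmetry of the cube. We claim that if $a,b$ lie in one chamber and $\|a\|,\|b\|\ge2^{n+1}$, then
$$
Q(0;a,b)\lesssim S_n^{-1/2}\,h(\|a\|)\,h(\|b\|). \tag{15}
$$
By symmetry we may take the chamber displayed above. Let
$$
\mathcal C_j=\{w:\ w_2,w_3\ge0,\ \ w_1-w_2-w_3\in\{0,2,4,\dots\},\ \ w_1<2^j\}.
$$
Any $w\in\mathcal C_n$ is reached from $0$ by steps $2e_1$, $e_1+e_2$ and $e_1+e_3$. Each step is a reflection in a plane $x_1=s$, $x_1+x_2=s$ or $x_1+x_3=s$, with $s<2^{n+1}-1\le a_1,b_1$. So each step moves the point to the side containing $a$ and $b$. Lemma 4(i) gives
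$$
Q(w;a,b)\ge Q(0;a,b)\qquad(w\in\mathcal C_n).
$$
For $m<2^j$, the set $\mathcal C_j$ has $\gtrsim(m+1)^2$ points with $w_1=m$. Hence
$$
\sum_{w\in\mathcal C_j}G(w)\gtrsim\sum_{m<2^j}(m+1)^2G_{3m}\gtrsim\chi_j .
$$

Apply (9) with $c=0$ and
$$
f=\sum_{j\le n}\frac{g_j}{D_j}\mathbf 1_{\mathcal C_j}.
$$
Since $g_j\chi_j=u_j$, the left side of (9) is $\gtrsim Q(0;a,b)^2S_n^2$.

For the right side, let $w,w'\in\mathcal C_j$ with $j\le n$, and let $2^i\le\|w-w'\|<2^{i+1}$. Then $i\le j$ and $2^n\le\|a\|/2\le\|a-w\|\le2\|a\|$. The same bounds hold for $b-w'$. Translation invariance and (1) give
$$
Q(w;a,w')\,Q(w';b,w)\lesssim p_i^2g_i^2\,h(\|a\|)\,h(\|b\|).
$$
For fixed $w\in\mathcal C_j$, the sum of $p_i^2g_i^2$ over $w'\in\mathcal C_j$ is $\lesssim D_j$. The double sum in (9) is therefore at most a constant times $h(\|a\|)h(\|b\|)$ times
$$
\sum_{l\le j\le n}\frac{g_l}{D_l}\,\frac{g_j}{D_j}\,8^lD_j=\sum_{l\le n}\frac{8^lg_l}{D_l}\sum_{j=l}^ng_j\lesssim S_n,
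$$
where we used (2). Since $G(a)G(b)\lesssim h(\|a\|)h(\|b\|)$, this proves (15).

*Step 2: all pairs.* Fix $n$, and let $i$ maximize $\chi_i/2^i$ over $0\le i\le n$. Then $u_j\le2^{i-j}u_i$ for $i\le j\le n$. With $i'=\max(i-4,0)$, this and (2) give
$$
S_n\le S_{i'}+D_{i'}^{-1}\sum_{i'<j\le n}u_j\lesssim S_{i'}.
$$
If $i<4$, then $p_n^2S_n\lesssim p_0^2S_0=1$.

Suppose $i\ge4$. By maximality $\chi_{i-1}\le\chi_i/2$. So the shell $2^{i-1}\le|x|<2^i$ carries half of $\chi_i$, and $G_{2^{i-1}}\ge g_i/16$. Consider the 26 nonzero points $c$ of $2^{i-3}\{-1,0,1\}^3$. Each satisfies
$$
G(c)\ge G_{2^{i-1}}\gtrsim g_i\gtrsim h(\|c\|).
$$
Every chamber contains three of these points, and these triples link all 26 of them. Thus any $a,b$ with $\|a\|,\|b\|\ge2^n$ are joined by a chain $a,c_1,\dots,c_m,b$, with $m\le26$, in which consecutive points share a chamber.

By (6), the ratio $Q(0;a,b)/(G(a)G(b))$ satisfies the triangle inequality in $a,b$. Applying (15) to each link, with $i-4$ in place of $n$, gives
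$$
Q(0;a,b)\lesssim S_{i'}^{-1/2}\big[h(\|a\|)G(b)+G(a)G(b)+G(a)h(\|b\|)\big].
$$
By (1), there is therefore an absolute constant $C_0$ such that
$$
p_n^2S_n\le C_0\qquad\text{for all }n. \tag{16}
$$

*Step 3: the recursion.* We have $S_0D_0=u_0$, and by (16)
$$
S_nD_n-S_{n-1}D_{n-1}=u_n+S_{n-1}p_n^2u_n\le(1+C_0)u_n .
$$
Hence $S_nD_n\le(1+C_0)U_n$. Since $U_n\lesssim U_{n-1}$ by (2),
$$
\log\frac{S_n}{S_{n-1}}\ge\frac{u_n}{S_nD_n}\ge\frac{u_n}{(1+C_0)U_n}\ge2\kappa\log\frac{U_n}{U_{n-1}}
$$
for some absolute $\kappa\in(0,1)$. As $S_0=p_0^{-2}\gtrsim1$, we obtain $S_n\gtrsim U_n^{2\kappa}$. Then (16) gives $p_n\lesssim U_n^{-\kappa}$, which is (13) by (2).

The bound on $T$ is the case $a=b$. If $2^n\le L<2^{n+1}$, summing it gives
$$
\chi_T(L)\lesssim\sum_{j\le n}u_jU_j^{-\kappa}\le\frac{U_n^{1-\kappa}}{1-\kappa}\lesssim B(L)^{1-\kappa}.\qquad∎
$$

We record two bounds for later use. Splitting the sum at $|a|=R$ and using Lemma 2, (13) and (1),
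$$
\sum_aQ(0;a,b)\lesssim h(\|b\|)\big(\chi(R)+B(R)^{-\kappa}\chi\big)\qquad(\|b\|\ge R). \tag{17}
$$
For $K\ge K_c/2$ and $|x-z|\le2$ we have $G(x,z)\gtrsim1$. Ginibre's inequality then gives
$$
\langle a+b-x-z\rangle\lesssim Q(x;a,b)+Q(z;a,b). \tag{18}
$$

## 5 Long-distance limit

Theorem 1 improves on the Gaussian bound only when the bubble is large. We now show that the bubble diverges, and draw the consequences for the two families of exponents.

### 5.1 $\eta$ type exponents

**Theorem 2.** *At $K=K_c$, $\sup_LL^{-3/2}\chi(L)=\infty$. In particular $B=\infty$, and $\chi_T(L)/B(L)\to0$ as $L\to\infty$.*

*Proof.* The second sentence follows from the first, the bound $\chi(L)^2\lesssim L^3B(L)$ and (14). For the first, let $K_c/2\le K<K_c$, $\Pi=\{x_1=0\}$ and $H=\{x_1>0\}$.

*Step 1: crossing a plane.* We claim that for $a,c\in H$,
$$
G(a,\rho c)\lesssim G_{a_1-1}\,G(a,c)+\sum_{x\in H}\sum_{v,z}\Delta_a(\rho v-x-z)\,G(x,c), \tag{19}
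$$
where $v,z\in H\cup\Pi$ satisfy $|v-x|,|z-x|\le2$. It suffices to work in a finite symmetric box, since $G$ is summable.

Remove $M_0$ and all arches, as in Section 3.2. The remaining edges do not meet $\Pi$. We obtain a positive measure $\mu$ on the removed data, independent of $a,x\in H$, with
$$
\int Z_t(q)^2\,d\mu=1,\qquad\{ax\}_{a-x}=\int\sqrt{(1-t_a)(1-t_x)}\;Z_t(q)\,Z_t(q+a-x)\,d\mu .
$$
Here $Z_t$ lives on $H$, and $q=-\frac12\operatorname{div}o_1$. Both $t$ and $q$ vanish at sites not visited by an arch.

Let $\mathcal V$ be the union of $\Pi$ and the visited sites. Let $\partial$ be the set of sites of $H$ at graph distance 1 from $\mathcal V$, and $\Omega$ the set of those at distance at least 2. For $a\in\Omega$,
$$
Z_t(q)\,G(a,c)\le\mathbf 1_{c\in\Omega}\,Z_t(q+a-c)+\sum_{x\in\partial}Z_t(q+a-x)\,G(x,c). \tag{20}
$$
This is the Lieb–Rivasseau inequality [7], and it follows by path switching [12]. Colour the edges of $Z(a-c)$ red and those of $Z_t(q)$ blue. The edges meeting $\Omega$ have the same couplings in both colours, and $q=0$ on $\Omega$. At the sites of $\Omega$, choose a uniform pairing compatible with the orientation in which the blue edges are reversed.

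The strand from the leg at $a$ ends either at the leg at $c\in\Omega$, or at a site $x\in\partial$. Exchange the colours along it. This preserves the weight and the pairing, and it is injective. The new divergences are $q+a-x$ and $x-c$, with $x=c$ in the first case. This proves (20).

Multiply (20) by $Z_t(q)\mathbf 1_{a\in\Omega}$, integrate, and use (12). The result is
$$
G(a,\rho c)\le\mathbb P(a\notin\Omega)\,G(a,c)+\sum_x\{ax;\,x\in\partial\}_{a-x}\,G(x,c),
$$
where $d\mathbb P=Z_t(q)^2d\mu$ and the braces are restricted to the indicated event.

If $x_1=1$, the brace is at most $\Delta_a(-x)$. This is the term of (19) in which $v=z$ is the neighbour of $x$ on $\Pi$.

If $x_1\ge2$ and $x\in\partial$, some arch contains an edge $e$ with an endpoint adjacent to $x$. Delete that copy of $e$ and put legs at its endpoints. The numbers $k_y$ do not change. The sum over copies of $e$ gives a factor $K/2$, and the lost arch gives a factor 2. Summing over the two orientations of $e$ bounds the contribution of $e$ by $K\sum\{ax\}_{a+v-x-z}$, where $(v,z)$ runs over the two orderings of its endpoints. Lemma 4(ii) now gives the second term of (19).

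For $a_1\ge2$, the same deletion bounds $\mathbb P(a\notin\Omega)$ by $K\sum G(z,\rho v)$, summed over the ordered edges $(v,z)$ with an endpoint equal or adjacent to $a$. This is $\lesssim G_{2a_1-3}\le G_{a_1-1}$. For $a_1=1$ use $G_0=1$. This proves (19).

*Step 2: summation.* Let $L$ be the largest integer with $\chi(2L)\le\chi/2$. It exists for $K$ near $K_c$, and $L\to\infty$ as $K\uparrow K_c$. Put $\varphi(n)=\max(-1,\min(1,n/L))$ and
$$
I_s(A)=\sum_{a\in\mathbb Z^3}\varphi(a_1-s)\,\langle a+A\rangle,\qquad N_m=\sup_{|x-z|\le2,\ |b-x|\ge m}\ \sum_a\langle a+b-x-z\rangle .
$$
Multiply (19) by $\varphi(a_1)$ and sum over $c\in H$ and over $a=ne_1$, $n\ge1$. The left side is at least $L\sum_{x_1\ge2L}G(x)\ge L\chi/12$. On the right, transverse translations let us put $x$ on the axis and sum $a$ over $H$. Hence
$$
L\lesssim\sum_{n\ge1}\varphi(n)G_{n-1}+\sum_{k\ge1}\max_{v,z}I_0(\rho v-x-z)\Big|_{x=ke_1}. \tag{21}
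$$

Fix $k$ and keep $b=\rho v$ fixed. Reflect the pair $x,z$ successively in the planes at heights $s_i=k+6i+3$, $i=0,1,\dots$. Let $A_i$ be the charge $b-x-z$ after $i$ reflections, when $x$ is at height $k+6i$. Lemma 4(iii) gives $I_{s_i}(A_i)\le I_{s_i}(A_{i+1})$. Moreover,
$$
|I_s(A_i)-I_{s'}(A_i)|\le\frac{|s-s'|}LN_{k+6i},\qquad|I_s(A_i)|\le N_{k+6i}.
$$
For $k<L$, stop when $k+6i\ge L$. This gives
$$
I_0(A_0)\lesssim\frac kLN_k+\frac1L\sum_{k\le m\le L}N_m+N_L .
$$
For $k\ge L$ use $I_0(A_0)\le N_k$. Since $N_m$ is nonincreasing, (21) becomes
$$
L\lesssim\sum_{m\ge1}\varphi(m)\,(G_{m-1}+N_m). \tag{22}
$$

*Step 3: contradiction.* Suppose that $\chi(n)=O(n^{3/2})$ at $K_c$. Then $G_{n-1}$ and $h(n)$ are $O(n^{-3/2})$, uniformly in $K\le K_c$. Also $\chi<2\chi(2L+2)=O(L^{3/2})$.

By (18) and Lemma 2, $N_m\lesssim\chi\,G_{\max(m-2,0)}$. So $\varepsilon=m^{3/2}N_m/\chi$ is bounded. We claim that $\varepsilon\to0$ as $m\to\infty$ and $K\uparrow K_c$ jointly.

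* If $B<\infty$ at $K_c$, then $m^3G_m^2\lesssim\sum_{|x|\ge m/6}G(x)^2\to0$ there. The claim follows from monotonicity in $K$.
* If $B=\infty$ at $K_c$, then (17) and (18) give $\varepsilon=O\big(\chi(R)/\chi+B(R)^{-\kappa}\big)$ for $m\ge R+1$. Let $K\uparrow K_c$ and then $R\to\infty$.

Now $\sum_m\varphi(m)m^{-3/2}=O(L^{-1/2})$, and any fixed number of terms of this sum contributes $O(L^{-1})$. Hence the right side of (22) is $o(L)$ as $K\uparrow K_c$. This is a contradiction. ∎

**Corollary.** *Suppose that at $K_c$ we have $G(x)=|x|^{-1-\eta+o(1)}$ and $T(x)=|x|^{-1-\eta_T+o(1)}$. Then $\eta\le1/2$ and*
$$
\eta_T\ge1+2\eta+\kappa\,(1-2\eta). \tag{23}
$$
*If moreover $|x|^{1+\eta}G(x)$ is bounded, then $\eta<1/2$, and therefore $\eta_T>1+2\eta$.*

*Proof.* If $\eta>1/2$, or if $\eta=1/2$ and $|x|^{3/2}G(x)$ is bounded, then $\chi(L)=O(L^{3/2})$. Theorem 2 excludes this. For $\eta\le1/2$ we have $g(n)=n^{-1-\eta+o(1)}$ and $B(n)=n^{1-2\eta+o(1)}$. Substituting these into the first bound of (14) gives (23). ∎

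In the conventions of [1], $2\beta/\nu=1+\eta$ and $2\beta_T/\nu=1+\eta_T$. Inequality (23) then reads
$$
\beta_T-2\beta\ge\tfrac12\,\kappa\,\nu\,(1-2\eta).
$$
The power-law scaling assumed in [1] includes the boundedness hypothesis of the Corollary, so it implies $\beta_T>2\beta$.

### 5.2 $\nu$ exponent

**Theorem 3.** *For $K_c/2\le K<K_c$,*
$$
\chi\gtrsim\frac{B^{\kappa/2}}{K_c-K}.
$$
*In particular, $(K_c-K)\chi\to\infty$ as $K\uparrow K_c$.*

*Proof.* Apply (7) in finite volume, followed by Ginibre monotonicity and (18). This shows that $\chi$ is locally Lipschitz in $K$, and that almost everywhere
$$
\frac{d\chi}{dK}\lesssim\sum_{a,b}Q(0;a,b)\lesssim\chi\,\chi(R)+B(R)^{-\kappa}\chi^2
$$
for any $R$. The second step uses Lemma 2 for $\|b\|<R$ and (17) otherwise.

Let $R$ be the least integer with $B(R)\ge B^{1/2}$. Then $B(R)\asymp B^{1/2}$ by (2). If $B$ exceeds a suitable absolute constant, then
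$$
B/2\le B-B(R)\le G_R\,\chi\lesssim g(R)\,\chi .
$$
Since $g(R)\chi(R)\lesssim B(R)$, it follows that $\chi(R)\lesssim\chi B^{-1/2}$. For bounded $B$ this inequality is trivial.

Hence $-d\chi^{-1}/dK\lesssim B^{-\kappa/2}$. We integrate from $K$ to $K_c$, using that $B$ increases with $K$ and that $\chi^{-1}\to0$. The last assertion follows from Theorem 2 and left-continuity. ∎

The usual scaling hypothesis gives $B\sim(K_c-K)^{-\nu(1-2\eta)}$ and $\gamma=\nu(2-\eta)$. Under that hypothesis, Theorem 3 gives $\gamma\ge1+\frac12\kappa\nu(1-2\eta)>1$, and so $\nu>1/(2-\eta)$.

## 6 Conclusions

For the three-dimensional O(2) model we have proved, with no scaling assumption, that $\chi_T(L)\lesssim B(L)^{1-\kappa}$ and that $B$ diverges at $K_c$. At criticality, the tensorial correlations are therefore not of Gaussian size. Under power-law scaling this proves the inequality $\beta_T>2\beta$, which was observed in [1] and has since rested on numerical and perturbative evidence.

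The result has three limitations.

* The constant $\kappa$ is small and we have not evaluated it, so the bounds do not compete with [2,3] as estimates of the exponents.
* If the exponents exist only in the logarithmic sense, (23) gives no gap in the borderline case $\eta=1/2$. This case is far from the measured $\eta\approx0.038$.
* Identity (3) is special to plane rotators, so the cases $N=3,4$ of [1] are not covered.
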